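\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\cM}{\mathcal M}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}

\title{Chaos and delocalization in a weakly random Hamiltonian flow\\ at fixed coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A classical particle moves in a bounded, time-independent random potential in $\R^d$, $d\ge2$, whose strength $\sqrt\delta$ is small but fixed. The potential is a smooth isotropic field with a finite range of dependence, plus a random $C^{2+\alpha}$ perturbation that may be as small as $\exp(-\delta^{-1/20})$. We study the limit of infinite time. With probability close to one, all transverse Lyapunov exponents are non-zero and of order $\delta^{1/3}$, and the particle is delocalized: it spends a vanishing fraction of time in every bounded set. The main step is to show that, even on a recurrent trajectory, the loss of hyperbolicity between the time scales $t$ and $2t$ is sublinear in $t$.
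\end{abstract}

\section{Introduction}

A particle in a weak random potential changes its direction through many small deflections. Kesten and Papanicolaou \cite{KP} proved, for a potential of size $\sqrt\delta$ in dimension $d\ge3$, that on times of order $\delta^{-1}$ the velocity converges to a Brownian motion on a sphere. The planar case was treated in \cite{DGL,KR2}. Komorowski and Ryzhik \cite{KR} reached the times $\delta^{-1-a}$, with $a>0$ small, and showed that the position is then close to a Brownian motion. Times beyond the kinetic one have since been reached for the hard sphere Lorentz gas \cite{LT}, and all polynomial times for the lattice mirror model in $d\ge4$ \cite{EGH}.

In each of these theorems the time is bounded once the small parameter is given. The question behind them is what happens in a given medium as $t\to\infty$. This has been answered for a related stochastic lattice model, the interchange process in $d\ge5$ \cite{ES}. For a Hamiltonian flow in a bounded random potential it was not known, as far as we are aware, whether a typical trajectory leaves every bounded set, or whether it has a positive Lyapunov exponent. Such flows are in general neither ergodic nor uniformly hyperbolic \cite{KS}. We refer to \cite{DL} for the state of the corresponding problem for billiards.

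We consider the motion with energy $1/2$ for the Hamiltonian
\begin{equation}\label{ham}
H(x,v)=\frac{|v|^2}{2}+U(x),\qquad U=\sqrt\delta\,V+\eps W,\qquad x,v\in\R^d,\quad d\ge2 .
\end{equation}
Here $V$ is a smooth field of the kind studied in \cite{KP,KR}. The field $W$ is an independent random series, bounded in $C^{2+\alpha}$, that contains randomness on all small scales. Its amplitude may be any number between $\exp(-\delta^{-1/20})$ and $\delta$. Neither field depends on time, so the dynamics is deterministic once the potential is chosen.

We show in this paper that for small fixed $\delta$, with probability close to one, the trajectory is hyperbolic and delocalized for all time. Theorem \ref{thm-chaos} states that its transverse Lyapunov exponents are non-zero, and gives their size. Theorem \ref{thm-deloc} states that it spends a vanishing fraction of time in any bounded set. Both hold in every dimension $d\ge2$.

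We do not prove the Brownian limit at fixed $\delta$, and we give no rate of escape. The perturbation $W$ is essential to our argument, and the case $\eps=0$ remains open. The results thus concern typical potentials near $\sqrt\delta V$, in the sense of prevalence \cite{KH}.

The main difficulty is familiar from the standard map. Expansion gained in one stretch of time can be cancelled in the next, and the orbit may keep returning to places where the potential has already been used. Cancellation is in fact typical among $C^1$ area-preserving maps that are not Anosov \cite{Bochi}. It can be prevented by noise that is renewed at every step \cite{BXY}, or by a specially designed perturbation \cite{BT}. Our randomness is static, and we have to find parts of it that the orbit uses only once. We do this by an induction on the return time, an idea taken from the work of Kaloshin and Hunt on periodic points \cite{KH}. The new point is the outcome. For $\alpha<1/2$, an orbit of length $t$ stays at distance $\exp(-t^\beta)$ from itself in phase space with some $\beta<1$. The cancellations are then sublinear, and they can be summed over dyadic time scales, as in \cite{GS}.

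The passage from hyperbolicity to delocalization is variational, in the spirit of \cite{Mather}. We join the unstable manifold of one point to the stable manifolds of very distant points by minimizing the optical length. The optical distance is controlled by two tools from first passage percolation, lattice animals \cite{CGGK} and averaging over the endpoint \cite{DH}. We finish with a Hopf argument along these connections, as in \cite{RRTU}, but we do not need them to be transversal.

The paper is organized as follows. Section \ref{sec-main} describes the medium and states the results. Section \ref{sec-scale} treats the flow on the time scale $\delta^{-1/3}$. Theorems \ref{thm-chaos} and \ref{thm-deloc} are proved in Sections \ref{sec-chaos} and \ref{sec-deloc}. The Appendix contains the proof of Lemma \ref{lem-perron}.

\section{The main results and preliminaries}\label{sec-main}

\subsection{The notation}

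We put
\[
m=d-1,\qquad \tau=\delta^{-1/3},\qquad t_0=\delta^{-2/5}.
\]
The constants $C,c>0$, and those implied by $O(\cdot)$, do not depend on $\delta$ or $\eps$. The symbol $o(1)$ refers to $\delta\to0$ and is uniform in $\eps$. We always take $\delta$ sufficiently small. For a linear map $A$ and a subspace $E$, we write $\det(A|E)$ for the factor by which $A$ expands volume in $E$. The $j$-th exterior power of $A$ is $\wedge^jA$.

\subsection{The random medium}

The field $V$ is centered, stationary, isotropic and not identically zero. Each of its derivatives is bounded by a deterministic constant. Its restrictions to two sets at distance greater than one are independent. An example is a centered sum of small radial bumps placed at the points of a Mat\'ern hard-core process.

Fix $\alpha\in(2/5,1/2)$ and a function $\chi\in C_c^\infty(\R^d)$ with $\chi\ge0$, and $\chi\ge1$ on $[-\frac12,\frac12]^d$. Let $P_{j,l}$, $j\ge0$, $l\in\Z^d$, be random polynomials of degree at most two. All their coefficients are independent, with a common compactly supported density $\varpi$ such that $\sqrt\varpi\in H^1(\R)$. Let $\zeta$ be uniform on $[0,1]^d$, and set
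\begin{equation}\label{W}
W(x)=\sum_{j\ge0}2^{-(2+\alpha)j}\sum_{l\in\Z^d}(\chi P_{j,l})\big(2^j(x+\zeta)-l\big).
\end{equation}
We take $V$, $\zeta$ and the polynomials independent. The field $W$ is stationary, and its $C^{2+\alpha}$ norm is bounded by a deterministic constant. We assume that
\begin{equation}\label{eps}
\exp(-\delta^{-1/20})\le\eps\le\delta .
\end{equation}
The condition on $\varpi$ is used in one way only. The squared Hellinger distance is subadditive over independent variables, so shifting the coefficients by a vector $b$ changes their law by at most $C|b|_{\ell^2}$ in total variation.

\subsection{The Hamiltonian flow and its linearization}

On the energy shell the speed is $n(x)=\sqrt{1-2U(x)}=1+O(\sqrt\delta)$. We identify the shell with $\cM=\R^d\times\mathbb S^{d-1}$, with points $z=(x,\hat v)$. The flow $\Phi_t$ on $\cM$ is of class $C^{1+\alpha}$, with uniform bounds for $|t|\le1$, and it preserves the volume $n^{d-2}dx\,d\hat v$. The direction $\hat v$ turns at a rate $O(\sqrt\delta)$. In particular, \emph{it changes by $o(1)$ during a time $O(t_0)$.}

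The particle $z(t)=(X(t),\hat v(t))$ starts at $X(0)=0$ with a uniformly distributed direction. We denote by $\PP$ the joint law of this direction and the medium. By Liouville's theorem, the medium seen from the particle and the direction form a stationary process under the measure ${\rm const}\cdot n(0)^{d-2}d\PP$. The density of this measure is $1+O(\sqrt\delta)$, which affects none of our estimates. We therefore use one symbol for both measures. We mean the weighted measure when we shift time, and the original one when we use independence.

We carry a uniformly distributed orthonormal frame of $\hat v^\perp$ along the trajectory by parallel transport. In this frame, transverse variations of the trajectory solve the Jacobi equation
\begin{equation}\label{jacobi}
\ddot y=-\mathcal R(t)y,\qquad \mathcal R=\nabla_\perp^2U+3n^{-2}\,\nabla_\perp U\otimes\nabla_\perp U .
\end{equation}
Its propagator $A(s,t)$ acts on $(y,\dot y)\in\R^{2m}$ and is symplectic. It is the derivative of the Poincar\'e map between the hyperplanes orthogonal to the trajectory at the times $s$ and $t$. By the theorem of Oseledets it has Lyapunov exponents $\pm\lambda_1,\dots,\pm\lambda_m$, where $\lambda_1\ge\dots\ge\lambda_m\ge0$ are random. A state is called \emph{hyperbolic} if it is Lyapunov regular and $\lambda_m>0$.

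\subsection{The limiting Jacobi equation}

Formally, $\mathcal R$ is $\sqrt\delta$ times a white noise on long time scales. This suggests that the solutions of \eqref{jacobi} grow on the time scale $\tau$, as is well known in the theory of ray focusing \cite{KW,APW}. To describe the limit, fix a unit vector $e$ and let
\[
\mathcal C(y)=\int_{\R}\E[V(0)V(ue+y)]\,du,\qquad y\in e^\perp\simeq\R^m .
\]
By isotropy, the Fourier transform $\hat{\mathcal C}\ge0$ is not identically zero. It is analytic, and hence positive almost everywhere. Let $\mathcal B$ be the Brownian motion in the symmetric $m\times m$ matrices with
\[
\E\big({\rm tr}\,\mathcal B(s)S\big)^2=s\,(2\pi)^{-m}\int(\xi\cdot S\xi)^2\hat{\mathcal C}(\xi)\,d\xi .
\]
This covariance is non-degenerate. Let $\bar A(s)$ be the propagator of
\begin{equation}\label{sde}
dy=p\,ds,\qquad dp=d\mathcal B\,y .
\end{equation}
The noise in \eqref{sde} and its brackets with the drift generate the Lie algebra $\mathfrak{sp}(2m)$, so $\bar A(1)$ has a density on the symplectic group. We use three standard consequences, see \cite[Part A, Chapters III and IV]{BL} and \cite{GM}.
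\begin{itemize}
\item The exponents of $\bar A$ are $\pm\gamma_j$, with $\gamma_1>\dots>\gamma_m>0$. We write $\Gamma_j=\gamma_1+\dots+\gamma_j$ and $\Gamma_0=0$.
\item As $s\to\infty$, $s^{-1}\E\log\det(\bar A(s)|a)\to\Gamma_m$ uniformly over Lagrangian planes $a$.
\item The unstable plane of $\bar A$ at time zero is a function of the past. Almost surely it has the form $\{p=Sy\}$.
\end{itemize}

\subsection{The main results}

Both theorems hold for every $d\ge2$, uniformly in $\eps$ satisfying \eqref{eps}. In both, the limit $t\to\infty$ is taken first.

\begin{theorem}\label{thm-chaos}
As $\delta\to0$, we have $\delta^{-1/3}(\lambda_1+\dots+\lambda_m)\to\Gamma_m$ in $L^1(\PP)$. Moreover, for every $\nu>0$,
\[
\PP\big[\lambda_m\ge(1-\nu)\gamma_m\,\delta^{1/3}\big]\to1 .
\]
\end{theorem}

\begin{theorem}\label{thm-deloc}
For every $\nu>0$ there is $\delta_0>0$ such that, for each $\delta\in(0,\delta_0]$,
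\[
\PP\left[\lim_{t\to\infty}\frac1t\int_0^t\mathbf 1_{\{|X(s)|\le R\}}\,ds=0\ \text{ for all }R>0\right]\ge1-\nu .
\]
\end{theorem}

In particular, the trajectory is unbounded with probability at least $1-\nu$, and $t^{-1}\int_0^t\E|X(s)|^2ds\to\infty$. The medium is ergodic under translations. Hence, in almost every realization, the states that are both hyperbolic and delocalized fill a fraction $1-o(1)$ of the energy shell.

\section{The flow on the Lyapunov time scale}\label{sec-scale}

Given a state with direction $e$, take its position as the origin and write $x=\tau se+y$, $y\in e^\perp$, and $p=\tau v_\perp$. We call $(s,y,p)$ the \emph{scaled coordinates} of that state. Put
\begin{equation}\label{Psi}
\Psi(s,y)=\tau^{-1/2}\int_0^{\tau s}V(ue+y)\,du,\qquad
\|\Psi\|_I=\sup_{s\in I,\ y\in\R^m}(1+|y|)^{-1/2}\sum_{j\le4}|\nabla^j_y\Psi(s,y)| .
\end{equation}
Note that $\partial_s\Psi=\tau^2\sqrt\delta\,V$.

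\begin{lemma}\label{lem-field}
Fix a base point, a direction and a bounded interval $I$.

(i) Let $h\ge1/\tau$ and let $B$ be a unit ball in $\R^m$. The random variable $h^{-1/2}\sup_{|s|\le h}\|\Psi(s,\cdot)\|_{C^4(B)}$ has a Gaussian tail, uniformly in $h$, $B$ and $\delta$. Consequently $\E\|\Psi\|_I\le C_I$, and the contribution of $|y|\ge J$ to $\|\Psi\|_I$ tends to zero in probability as $J\to\infty$, uniformly in $\delta$.

(ii) In the norm $\|\cdot\|_I$, the field $\Psi$ converges in law to a centered Gaussian field with independent increments in $s$ and covariance $|s|\,\mathcal C(y-y')$.

(iii) The support of the limit law contains $s\,g(y)$ for every $g\in C_c^\infty(\R^m)$.
\end{lemma}

\begin{proof}
Split the integral in \eqref{Psi} into pieces of unit length. These are bounded, centered, finitely dependent random vectors in the Hilbert space $H^{d+4}(B)\subset C^4(B)$. The maximal Hoeffding inequality \cite{Pinelis} gives the tail bound. A union bound over unit balls gives the rest of (i). The invariance principle in Hilbert space, together with (i), gives (ii). The Cameron--Martin space of the limit contains $sg(y)$ whenever $\int|\hat g|^2/\hat{\mathcal C}<\infty$. Restricting $\hat g$ to $\{\hat{\mathcal C}>\nu\}$ and letting $\nu\to0$ gives (iii).
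\end{proof}

Fix a block length $K\ge1$. For $k\in\Z$, let $f_k$ be the Poincar\'e map from the hyperplane orthogonal to the trajectory at time $kK\tau$ to the one at time $(k+1)K\tau$. We write it in the scaled coordinates $(y,p)$ of the two states, so that $f_k(0)=0$. Put $A_k=Df_k(0)$, and let $N_k$ be the least $N\ge1$ such that $\|Df_k\|_{C^\alpha(|z|\le1/N)}\le N$. Let $\Psi_k$ be the field \eqref{Psi} of the state $z(kK\tau)$, restricted to $0\le s\le K$. All these sequences are stationary.

\begin{lemma}\label{lem-maps}
(i) The variable $\log N_0$ has an exponential tail, uniformly in $\delta$.

(ii) Up to an error that tends to zero in probability in $C^{1+\alpha}(|z|\le1)$, the map $f_k$ is an almost surely continuous function of $\Psi_k$. In the same sense it is a function of the field $\Psi$ of the initial state, and for $k<0$ only $s\le0$ is involved. The matrix $A_0$ converges in law to $\bar A(K)$.

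(iii) The sequence $(\Psi_k)$ converges in law to an independent sequence. Uniformly in $0\le kK\tau\le2t_0$, the field $\Psi_k$ is asymptotically independent of $A(0,kK\tau)$.
\end{lemma}

\begin{proof}
With $s$ as the time variable, the motion in $(y,p)$ has the Hamiltonian
\[
-\tau^2\sqrt{n^2-|p|^2/\tau^2}=-\tau^2+\tfrac12|p|^2+\partial_s\Psi(s,y)+O(\delta^{1/3}).
\]
The error is measured in $C^{2+\alpha}$ on bounded sets of $(y,p)$. It includes $\tau^2\eps W$, by \eqref{eps}. The canonical substitution $q=p+\nabla\Psi$ turns the Hamiltonian, up to a constant, into $\frac12|q-\nabla\Psi|^2+O(\delta^{1/3})$. The flow of the main term depends continuously on $\Psi$ in $C^{1+\alpha}$, as long as it exists. For the limit field it exists for all times, since it solves $dy=p\,ds$, $dp=-\nabla\Psi(ds,y)$. Its linearization along a solution is \eqref{sde}. The hyperplanes that define $f_k$ differ from those of constant $s$ by a tilt $O(1/\tau)$ and a shift $o(1)$ in the original units, which contributes $o(1)$. This proves (ii).

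For (i), cut the block into sub-blocks of scaled length $h\in[1/\tau,c]$, and use the scaled coordinates of the starting state in each of them. Suppose that on each sub-block the corresponding field has $C^4$ norm at most one for $|y|\le1$. Then each of the Poincar\'e maps has $C^{1+\alpha}$ norm at most $C$ on a ball of radius $c$, and $\log N_0\le CK/h$. By stationarity and Lemma \ref{lem-field}(i), this fails with probability at most $CKh^{-1}e^{-c/h}$. For $h=1/\tau$ it never fails.

For (iii), let $t=kK\tau\le2t_0$. The trajectory on $[0,t]$ is almost straight, so it lies behind the hyperplane orthogonal to it at time $t$. Partition the values of the position and the frame at time $t$ into cells of diameter $\delta^{10}$. The event that they fall in a given cell is determined by $W$ and by the restriction of $V$ to a deterministic half-space, whose boundary passes within $O(1)$ of $X(t)$. On that event the same data determine $A(0,t)$ and, for fixed $k$, the earlier fields $\Psi_i$ on bounded sets of $y$. Deleting an interval of length $O(1)$ from the integral \eqref{Psi} changes $\Psi_k$ by $O(\tau^{-1/2})$. What remains is independent of that half-space, and Lemma \ref{lem-field} applies to it.
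\end{proof}

\section{From finite to infinite times: proof of Theorem \ref{thm-chaos}}\label{sec-chaos}

\subsection{Outline of the proof}

Suppose that a piece of the trajectory is at distance $\rho$ in phase space from all the rest of it. Then the terms of \eqref{W} on the scale $\rho$ along that piece are used only once. They randomize the outgoing state on the scale $\rho^{3/2+\alpha}$, so a later return to a much smaller distance is unlikely. The midpoint of a loop of duration $2t$ is within time $t$ of the whole loop. Hence doubling the time multiplies the logarithm of the return distance by about $3/2+\alpha$, which is less than $2$. This is Proposition \ref{prop-return}. The same terms also rotate tangent planes, and so limit the cancellation between the expansions in the past and in the future. This is Proposition \ref{prop-cancel}.

Fix $\iota>0$ so small that
\begin{equation}\label{iota}
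\sigma:=\tfrac32+\alpha+2\iota<2,\qquad 2\alpha^2+\tfrac12\alpha>\tfrac12+\iota ,
\end{equation}
and put $\beta=\log_2\sigma<1$. The two conditions explain the range of $\alpha$. We measure the distance between states up to time reversal:
\[
{\rm dist}\big((x,\hat v),(x',\hat v')\big)=|x-x'|+\min_\pm|\hat v\pm\hat v'| .
\]
For $t\ge t_0$ let $\rho_t=\exp(-\delta^{-1/20}\log^2t)$. If $\rho\le\rho_t$, then by \eqref{eps} any fixed power of $t/\eps$ is $\rho^{-o(1)}$.

\subsection{A local perturbation of the trajectory}

Let $t\ge t_0$, $\ell=1/\lceil10t\rceil$ and $\rho=2^{-j}\le\rho_t$. We follow the trajectory on a time window of length at most $3t$. By stationarity, the particle may be taken to start at the beginning of the window. Let $I=[s_0,s_0+\ell]$ be a deterministic interval in the window.

Let $\Gamma$ be the trajectory on $I$ that starts from the true position and velocity at time $s_0$, but moves in the potential from which level $j$ of \eqref{W} has been removed. That level exerts a force $O(\rho^{1+\alpha})$, so the true trajectory is within $O(\rho^{1+\alpha})$ of $\Gamma$. Put
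\[
I_1=[s_0+\ell/8,\,s_0+\ell/4],\qquad I_2=[s_0+5\ell/8,\,s_0+3\ell/4].
\]
Let $Z_i$ be the set of $l\in\Z^d$ for which the cube of side $\rho$ centered at $\rho l-\zeta$ meets $\Gamma(I_i)$. For such $l$, choose a point $x_l$ of the intersection, let $\Pi_l$ be the projection orthogonal to $\Gamma$ at $x_l$, and put $\chi_l(x)=\chi((x+\zeta)/\rho-l)$. The \emph{tube} is the union of the supports of $\chi_l$, $l\in Z_1\cup Z_2$. We call $I$ \emph{free} if the trajectory does not meet the tube at any time of the window outside $I$.

\begin{lemma}\label{lem-free}
Suppose that ${\rm dist}(z(s),z(s'))>r$ for all $s\in[k,k+1]$ and all $s'$ in the window with $|s-s'|\ge1$. If $\rho\le r/t^2$, then one of the $1/\ell$ consecutive subintervals of $[k,k+1]$ of length $\ell$ is free.
\end{lemma}

\begin{proof}
The tube lies within $O(\rho)$ of the middle part of $X(I)$. Times that are outside $I$ but within distance two of it therefore cause no contact.

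Consider $s\in[k,k+1]$ and $s'$ with $|s-s'|\ge1$ and $|X(s)-X(s')|\le C\rho$. Reverse the second passage, if necessary, so that the angle between the two velocities is acute. The two speeds differ by $O(\rho)$. Hence the difference $u$ of the velocities satisfies $|u|\ge cr$, and its component orthogonal to $v(s')$ is at least $|u|/2$. Since $\nabla^2U=O(\sqrt\delta)$,
\[
X(s+a)-X(s'+a)=au+O(\rho+\sqrt\delta\,|a||u|),\qquad|a|\le3 .
\]
The direction of the second passage varies by $O(\sqrt\delta)$ in this range. So $X(s+a)$ is at distance at least $c|a|r-C\rho$ from that passage.

It follows that the times in $[k,k+1]$ at which the particle is within $C\rho$ of a given other piece of unit duration form a set of diameter $O(\rho/r)=O(t^{-2})$. This set meets at most two subintervals. There are at most $3t+1$ pieces and at least $10t$ subintervals.
\end{proof}

Put $\eta=\rho^{1/2+\alpha+\iota}$. For $\theta=(\theta_0,\theta')\in[-1,1]^{1+2m}$, where $\theta'=(\theta_1,\theta_2)$ and $\theta_1,\theta_2\in\hat v(s_0)^\perp\simeq\R^m$, let
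\begin{equation}\label{h}
h_\theta(x)=\eta\sum_{i=1}^2\sum_{l\in Z_i}\chi_l(x)\Big[\frac{\theta_0}2|\Pi_l(x-x_l)|^2+\rho\,\theta_i\cdot\Pi_l(x-x_l)\Big].
\end{equation}
Let $\Sigma$ be the hyperplane orthogonal to $\Gamma$ at its endpoint. Start from $z(s_0)$ in the potential $U+h_\theta$, and let $(y,v_\perp)$ be the coordinates of the \emph{exit state}, at which the particle crosses $\Sigma$. Put $w(\theta)=(y/\ell,v_\perp)/(\rho\eta\ell)$. Let $T(\theta)$ be the propagator of \eqref{jacobi} up to the exit.

\begin{lemma}\label{lem-control}
(i) Let $\mathcal E$ be an event on which the trajectory does not meet the tube before $s_0$. Suppose that, for every medium with this last property, the fraction of the $\theta$ for which $U+h_\theta$ belongs to $\mathcal E$ is at most $\kappa$. Then $\PP(\mathcal E)\le C(\kappa+\rho^\iota/\eps)$.

(ii) There is a matrix $L$ with $\|L^{\pm1}\|\le C$ such that $\partial_{\theta'}w=L+o(1)$ and $\partial_{\theta_0}w=O(\rho^\alpha)$, uniformly in $\theta$.

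(iii) If $w(\tilde\theta)=w(\theta)$, then
\[
T(\theta)^{-1}T(\tilde\theta)={\rm Id}+\eta(\tilde\theta_0-\theta_0)\,\mathcal JQ+O(\eta\rho^{c}),
\]
where $\mathcal J$ is the standard symplectic matrix and $Q$ is a symmetric matrix, depending on $\theta$, with $c\ell^3\le Q\le C$.
\end{lemma}

\begin{proof}
(i) Fix the values of $Z_1$ and $Z_2$. Condition on the initial direction and on all the randomness except the polynomials $P_{j,l}$ with $l\in Z_1\cup Z_2$. The event that the two sets take these values and that the past avoids the tube does not depend on those polynomials. On this event, neither does $h_\theta$. Adding $h_\theta$ shifts $O(1/\rho)$ coefficients, each by $O(\eta\rho^{-\alpha}/\eps)$. The shift has $\ell^2$ norm $O(\rho^\iota/\eps)$, which bounds the change of the conditional law in total variation. Average over $\theta$, and sum over the values of $Z_1,Z_2$, which give disjoint events.

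(ii) We have $\nabla^kh_\theta=O(\eta\rho^{2-k})$. In particular the added force is $O(\rho\eta)\ll\rho^{1+\alpha}$, and the perturbed trajectory is also within $O(\rho^{1+\alpha})$ of $\Gamma$. Along it, $|\Pi_l(x-x_l)|=O(\rho^{1+\alpha})$ on the support of $\chi_l$. Put $\chi^i(s)=\sum_{l\in Z_i}\chi_l(\Gamma(s))$. This function is bounded, is at least one on $I_i$, and is supported within $O(\rho)$ of $I_i$. Along the perturbed trajectory,
\begin{align*}
\nabla\partial_{\theta_i}h_\theta&=\rho\eta\,(\chi^i(s)\,{\rm Id}+o(1)),\quad i=1,2,\\
\nabla\partial_{\theta_0}h_\theta&=O(\eta\rho^{1+\alpha}),\\
\nabla^2_\perp\partial_{\theta_0}h_\theta&=\eta\,\big((\chi^1+\chi^2)(s)\,{\rm Id}+O(\rho^\alpha)\big).
\end{align*}
The Hessian of $U+h_\theta$ is $o(1)$, so the variational equation is that of free motion with the above forcing, up to a relative error $o(1)$. The second line gives the bound on $\partial_{\theta_0}w$. The first line gives $\partial_{\theta'}w=L+o(1)$ with
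\[
L=-\begin{pmatrix}c_1a_1&c_2a_2\\ c_1&c_2\end{pmatrix}\otimes{\rm Id},\qquad
c_i=\frac1\ell\int\chi^i\,ds,\qquad a_i=\frac1{c_i\ell^2}\int(s_0+\ell-s)\chi^i\,ds .
\]
Here $c\le c_i\le C$ and $a_1-a_2\ge1/4$.

(iii) By (ii), $|\tilde\theta'-\theta'|=O(\rho^\alpha)$. The two trajectories, their frames and their exit times therefore differ by $O(\Delta)$, where $\Delta=\eta\rho^{1+\alpha}$. Since $\nabla^2U$ is $\alpha$-H\"older, the two matrices $\mathcal R$ in \eqref{jacobi} differ by
\[
\eta(\tilde\theta_0-\theta_0)(\chi^1+\chi^2)\,{\rm Id}+O(\eta\rho^\alpha+\Delta^\alpha).
\]
The second condition in \eqref{iota} gives $\Delta^\alpha\le\eta\rho^c$. Duhamel's formula now yields the claim, with the quadratic form $Q(u)=\int(\chi^1+\chi^2)|y_u(s)|^2ds$. Here $y_u$ is the solution of \eqref{jacobi} with initial data $u$. It is close to an affine function of $s$, so $Q(u)\ge c\ell^3|u|^2$.
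\end{proof}

\subsection{An estimate of the close returns}

Let
\[
q(t,r)=\PP\big[{\rm dist}(z(s),z(s'))\le r\ \text{ for some } s\in[0,1],\ s'\in[s+1,s+t]\big].
\]
The trajectory is almost straight for a time $t_0$, so $q(t_0,r)=0$ for $r<1/4$.

\begin{proposition}\label{prop-return}
There is $C_0\ge1$ such that for all $t\ge t_0$,
\[
q(t,r(t))\le t^{-10},\qquad r(t):=\exp\big\{-C_0\,\delta^{-1/20}(t/t_0)^\beta\log^3t\big\}.
\]
\end{proposition}

\begin{proof}
We first show that for $t\ge t_0$ and $r\le\rho_t$,
\begin{equation}\label{rec}
q(2t-10,r^\sigma)\le Ct\,q(t,r)+r^{\iota/2}.
\end{equation}
Consider a return to distance $r^\sigma$ at a time $s'\in[t_0,2t-9]$, and let $k=\lfloor s'/2\rfloor$. Every time in $[0,s']$ is within $t$ of every time in $[k,k+1]$. By stationarity, outside an event of probability $Ct\,q(t,r)$ the hypothesis of Lemma \ref{lem-free} holds in the window $[0,s']$. Let $\rho$ be the largest power of two not exceeding $r/t^2$. Then, for one of $O(t^2)$ deterministic intervals $I$, the following event $\mathcal E_I$ occurs. The trajectory avoids the tube before $I$. After the exit it comes within distance $r^\sigma$ of $z([0,1])$, in a time at most $2t$ and before it meets the tube again.

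Fix a medium in which the past avoids the tube, and suppose that $U+h_\theta\in\mathcal E_I$. Then the piece $z([0,1])$ does not depend on $\theta$. The exit state lies in the set $\Omega$ of states on $\Sigma$ whose trajectory \emph{in the potential $U$} comes within $r^\sigma$ of that piece before time $2t$. Such a trajectory spends a unit time within $Cr^\sigma$ of $z([-1,2])$, and this neighborhood has volume $O(r^{2m\sigma})$. The flow preserves volume, and a trajectory crosses the relevant part of $\Sigma$ at most $Ct$ times. Hence $\Omega$ has $2m$-dimensional measure $O(tr^{2m\sigma})$.

By Lemma \ref{lem-control}(ii), the exit state is an injective function of $\theta'$, with Jacobian at least $c\,(\rho\eta\ell)^{2m}\ell^m$. Since $\rho\eta=\rho^{\sigma-\iota}$, the fraction of the $\theta$ with $U+h_\theta\in\mathcal E_I$ is at most $t^Cr^{2m\iota}$. Lemma \ref{lem-control}(i) and a sum over $I$ give \eqref{rec}.

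Now fix $t\ge t_0$ and put $b=\delta^{-1/20}\log^3t$, $t_{i+1}=2t_i-10$ and $r_i=\exp(-b\sigma^i)$. Let $k$ be the first index with $t_k\ge t$, so that $k\le\log_2(t/t_0)+2$. We iterate \eqref{rec}, starting from $q(t_0,r_0)=0$, and obtain
\[
q(t_k,r_k)\le k\,(Ct)^ke^{-\iota b/2}\le t^{-10}.
\]
Finally, $\sigma^k\le C_0(t/t_0)^\beta$.
\end{proof}

\subsection{An estimate of the cancellations}

Let $\mathcal L(t)=\E\log\|\wedge^mA(0,t)\|$.

\begin{proposition}\label{prop-cancel}
For all $t\ge t_0$,
\[
\mathcal L(2t)\ge2\mathcal L(t)-C\delta^{-1/20}(t/t_0)^\beta\log^3t .
\]
\end{proposition}

\begin{proof}
We use the window $[-t,t+2]$. Let $\rho$ be the largest power of two not exceeding $r(t+3)/t^2$. By Proposition \ref{prop-return} and Lemma \ref{lem-free}, with probability at least $1-Ct^{-9}$ one of the subintervals $I$ of $[0,1]$ is free.

Fix $I$. Let $A^-=A(-t,s_0)$, let $T$ be the propagator from $s_0$ to the exit, and let $A^+$ be the propagator over a time $t$ after the exit. By the polar decomposition in the symplectic group, the $m$ most expanded singular directions of a symplectic matrix can be chosen to span a Lagrangian plane. Let $a$ be the image of this plane for $A^-$. Let $b$ be the orthogonal complement of this plane for $A^+$; it is also Lagrangian. Then
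\begin{equation}\label{prod}
\|\wedge^m(A^+TA^-)\|\ge c\,\|\wedge^mA^+\|\,\|\wedge^mA^-\|\,D(Ta,b),
\end{equation}
where $D(a',b)$ is the product of the sines of the principal angles between $a'$ and $b$.

Let $\mathcal E_I$ be the event that $I$ is free and $D(Ta,b)\le\rho^{4m}$. We estimate the fraction of the $\theta$ with $U+h_\theta\in\mathcal E_I$. The plane $a$ does not depend on $\theta$. When $I$ is free, $b$ depends on $\theta$ only through the exit state $w$. By Lemma \ref{lem-control}(ii) we may change variables from $(\theta_0,\theta')$ to $(\theta_0,w)$. The Jacobian is bounded above and below, and $w$ ranges over a set of bounded diameter.

Fix $w$ and one parameter $\theta$ with this exit state. Choose a Lagrangian plane that makes angles at least $c$ with both $a$ and $T(\theta)^{-1}b$. In the corresponding chart of the Lagrangian Grassmannian, planes are symmetric matrices, and we may arrange that $T(\theta)^{-1}b$ is the zero matrix. By Lemma \ref{lem-control}(iii), if $w(\tilde\theta)=w$ then the plane $T(\theta)^{-1}T(\tilde\theta)a$ is represented by
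\[
S+\eta(\tilde\theta_0-\theta_0)Q'+O(\eta\rho^c).
\]
Here $S$ and $Q'$ do not depend on $\tilde\theta$. Up to a sign, $Q'$ is the restriction of $Q$ to $a$ written in the chart, so $\pm Q'\ge c\ell^3$. Each ordered eigenvalue of $S+\eta(\tilde\theta_0-\theta_0)Q'$ is monotone in $\tilde\theta_0$, with slope at least $c\eta\ell^3$ in modulus. Hence, outside a set of $\tilde\theta_0$ of measure $O(\rho^c/\ell^3)$, all eigenvalues of the full matrix exceed $\eta\rho^c$ in modulus. For those parameters $D(Ta,b)\ge c(\eta\rho^c)^m>\rho^{4m}$.

Lemma \ref{lem-control}(i) gives $\PP(\mathcal E_I)\le C(\rho^c\ell^{-3}+\rho^\iota/\eps)\le t^{-10}$. Changing the endpoints of a time interval by $O(1)$ changes the logarithms of the norms by $O(1)$. So by \eqref{prod}, with probability at least $1-Ct^{-9}$,
\[
\log\|\wedge^mA(-t,t)\|\ge\log\|\wedge^mA(-t,0)\|+\log\|\wedge^mA(0,t)\|-C\log(1/\rho).
\]
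On the remaining event all three logarithms are $O(t)$. Taking expectations completes the proof.
\end{proof}

\subsection{The proof of Theorem \ref{thm-chaos}}

Put $\Lambda_j=\tau(\lambda_1+\dots+\lambda_j)$ and $\Lambda_0=0$. By the subadditive ergodic theorem, $\Lambda_j$ is at most the conditional expectation of $K^{-1}\log\|\wedge^jA_0\|$ given the invariant $\sigma$-algebra. Lemma \ref{lem-maps}(i),(ii) gives
\[
\limsup_{\delta\to0}\E(\Lambda_j-\Gamma_j)_+\le\E\big|K^{-1}\log\|\wedge^j\bar A(K)\|-\Gamma_j\big| .
\]
The right side tends to zero as $K\to\infty$. Therefore
\begin{equation}\label{upper}
\E(\Lambda_j-\Gamma_j)_+\to0,\qquad 1\le j\le m .
\end{equation}

For the lower bound, fix $\nu>0$. Choose $K$ so that $\E\log\det(\bar A(K)|a)\ge K(\Gamma_m-\nu)$ for all Lagrangian planes $a$. Let $t_*\in[t_0,2t_0]$ be a multiple of $K\tau$. Fix a Lagrangian plane $a_0$ and put $a_{k+1}=A_ka_k$. By Lemma \ref{lem-maps},
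\[
\E\log\det(A_k|a_k)\ge K(\Gamma_m-\nu)-o(1),
\]
uniformly for $kK\tau\le t_*$. The passage to scaled coordinates changes logarithms of norms by $O(\log\tau)=o(t_*/\tau)$. Summing over $k$, we get $\tau\mathcal L(t_*)/t_*\ge\Gamma_m-\nu-o(1)$.

We now apply Proposition \ref{prop-cancel} at the times $2^kt_*$. Since $\beta<1$,
\[
\E\Lambda_m=\lim_{t\to\infty}\frac{\tau\mathcal L(t)}t\ge\frac{\tau\mathcal L(t_*)}{t_*}-C\,\frac{\tau\,\delta^{-1/20}}{t_0}\sum_{k\ge0}2^{-(1-\beta)k}\log^3(2^kt_*).
\]
The last term is $O(\delta^{1/60}\log^3(1/\delta))$. As $\nu$ is arbitrary, $\liminf\E\Lambda_m\ge\Gamma_m$. Together with \eqref{upper} this gives $\Lambda_m\to\Gamma_m$ in $L^1$. Finally $\tau\lambda_m=\Lambda_m-\Lambda_{m-1}$, and \eqref{upper} with $j=m-1$ gives the second assertion. \qed

\section{From chaos to delocalization: proof of Theorem \ref{thm-deloc}}\label{sec-deloc}

\subsection{Outline of the proof}

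We show that a typical unstable manifold contains a disk of unit size in the scaled coordinates. This disk is a wave front. With a small but fixed probability, the medium just ahead of it acts as a strong diverging lens. Consider two such states that are far apart and face each other. The shortest optical path between their disks starts and ends at interior points, and is therefore a true connecting orbit. In this way a single disk is connected to a set of states of infinite volume. The Hopf argument shows that this cannot happen for a localized trajectory.

We need the following results of Pesin \cite{Pesin}, see \cite[Chapters 7 and 8]{BP}. They are usually stated for compact manifolds. Their proofs use compactness only through Lyapunov regularity and uniform $C^{1+\alpha}$ bounds, and we have both. A hyperbolic state $z$ has weak stable and unstable manifolds $W^s(z)$ and $W^u(z)$ of dimension $m+1$. They consist of the states whose orbits approach that of $z$ exponentially, up to a time shift, in the future and in the past respectively. Their intersections with transversal hyperplanes are Lagrangian. Both families are absolutely continuous. That is, the hyperbolic set is, up to a null set, a countable union of blocks with the following property. The local leaves through a block have uniform size, and the volume on their union is the product of the leaf volume and a transversal measure, with a density bounded above and below. We use two consequences.
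\begin{itemize}
\item[(P1)] If $\mathcal N\subset\cM$ is a null set, then $\mathcal N\cap W^u(z)$ is null in $W^u(z)$ for almost every hyperbolic $z$.
\item[(P2)] If $Z\subset\cM$ has zero $m$-dimensional Hausdorff measure, then $W^s(z')\cap Z=\emptyset$ for almost every hyperbolic $z'$.
\end{itemize}
The first is Fubini's theorem. For the second, consider the local leaves of one block that meet a ball of radius $r$. Each has leaf volume at least $cr^{m+1}$ in the doubled ball, whose volume is $O(r^{2m+1})$. So these leaves have transversal measure $O(r^m)$, and the local leaves that meet $Z$ form a null set. Apply this to the countably many sets $\Phi_tZ$ with $t$ rational.

\subsection{The unstable disks}

Let $c_0\in(0,1)$. We say that a state $z$ \emph{has a disk} if it is hyperbolic and, in its scaled coordinates, $W^u(z)$ contains a set
\[
\mathcal D(z)=\{s=0,\ |y|\le c_0,\ p=\nabla S(y)\},\qquad S\in C^1,\quad|S|\le1 .
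\]
The next lemma is a version of the Hadamard--Perron theorem. Its proof is given in the Appendix.

\begin{lemma}\label{lem-perron}
Let $f_k$, $k<0$, be maps defined near $0\in\R^{2m}$, with $f_k(0)=0$, with $A_k=Df_k(0)$ symplectic, and with $N_k$ as in Section \ref{sec-scale}. Let $E_k$ be Lagrangian planes with $A_kE_k=E_{k+1}$, and put $g_k=-\log\|(A_k|_{E_k})^{-1}\|$. Let $g>0$, $\omega=\alpha g/100$, and suppose that
\begin{equation}\label{Theta}
\Theta:=\sup_{k<0}\Big(\Big|\sum_{j=k}^{-1}(g_j-g)\Big|+\log N_k-\omega|k|\Big)\le\Theta_0 .
\end{equation}
Then for every $\nu>0$ there is a $\nu$-Lipschitz graph through $0$ over a ball in $E_0$, all of whose points have backward orbits that tend to $0$ exponentially. The radius of the ball depends only on $\nu,g,\Theta_0$ and $\alpha$.
\end{lemma}

\begin{proposition}\label{prop-disk}
One can choose $K$ and $c_0$ so that the following holds. For every $\nu'>0$ there are $J$ and a set $\cG$ of values of $(f_{-J},\dots,f_{-1})$, which is a continuity set of probability at least $1/2$ for their limit law, such that
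\[
\limsup_{\delta\to0}\PP\big[(f_{-J},\dots,f_{-1})\in\cG,\ z(0)\text{ has no disk}\big]\le\nu' .
\]
\end{proposition}

\begin{proof}
Choose $K$ so large that, for the limit equation \eqref{sde}, the logarithm of the least expansion of $\bar A(K)$ on its unstable plane has a positive mean $g$. This is possible because $\gamma_m>0$. Let $E_k$ be the unstable Oseledets plane of the trajectory at time $kK\tau$, in scaled coordinates. On the non-hyperbolic event, which has probability $o(1)$, let it be a fixed Lagrangian plane.

\emph{The limit law.} The laws of the stationary sequences $(f_k,E_k)$ are tight. In any limit the $f_k$ are independent and $E_{k+1}=A_kE_k$. Theorem \ref{thm-chaos} and Lemma \ref{lem-maps}(i) show that in the limit $\E\log\det(A_0|E_0)=K\Gamma_m$. An invariant $m$-plane on which volume grows at this maximal rate is the unstable plane, because $\gamma_m>0$. So the limit is unique, and in it $(E_k)_{k\le0}$ is a function of $(f_k)_{k<0}$. By the ergodic theorem, the quantity \eqref{Theta} for the limit, denoted by $\bar\Theta$, is almost surely finite.

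\emph{The distant past.} We claim that for every $\nu'>0$ there is $J_0$ such that, for small $\delta$ and with probability at least $1-\nu'$, all terms in \eqref{Theta} with $|k|\ge J_0$ are negative. By the convergence in law and uniform integrability, we can first choose $J_1$ so that the average of $g_j-g$ over $J_1$ consecutive blocks has $L^1$ norm at most $\nu'\omega/100$ for small $\delta$. By the maximal ergodic inequality, $|\sum_{j=k}^{-1}(g_j-g)|\le\omega|k|/2$ for all multiples $k$ of $J_1$, outside an event of probability $\nu'/2$. Since $|g_j|\le\log N_j$, Lemma \ref{lem-maps}(i) and a union bound control the remaining terms for $|k|\ge J_0$, if $J_0$ is large.

\emph{Conclusion.} Realize the convergence in law as almost sure convergence. By the claim, $\Theta\le\bar\Theta_++1$ with probability $1-o(1)$. Choose $\Theta_0$ so that, in the limit, the event
\[
\{\bar\Theta\le\Theta_0,\ \ E_0=\{p=Sy\}\text{ with }\|S\|\le\Theta_0\}
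\]
has probability at least $3/4$. On this event, and outside one of probability $o(1)$, Lemma \ref{lem-perron} applies to the true maps. It gives an $m$-dimensional piece of $W^u(z(0))$ that is a graph over $|y|\le c_0$, with $|p|\le1$, where $c_0$ depends only on $\Theta_0$, $g$ and $\alpha$. This piece is Lagrangian, so it is a disk. The displayed event is measurable with respect to the limit sequence $(f_k)_{k<0}$. It can therefore be approximated in probability, as well as we wish, by a continuity set $\cG$ that involves finitely many $f_k$.
\end{proof}

\subsection{The optical distance}

Let $d(x,x')$ be the infimum of $\int n\,|dx|$ over the curves that join $x$ to $x'$. By the Maupertuis principle, the minimizing curves are trajectories of energy $1/2$. Fix a unit vector $e$. The function $\bar d(R)=\E\,d(0,Re)$ is Lipschitz and subadditive, so $\bar d(R)/R$ has a limit $\mu$.

\begin{lemma}\label{lem-mu}
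We have $\mu\ge1-C/\tau^2$.
\end{lemma}

\begin{proof}
Let
\[
u(x)=x\cdot e+\sqrt\delta\int_0^\tau(1-a/\tau)V(x+ae)\,da,\qquad\text{so that}\qquad
\partial_eu=1-\sqrt\delta V+\frac{\sqrt\delta}\tau\int_0^\tau V(x+ae)\,da .
\]
Tile $\R^d$ by cells of length $\tau$ in the direction $e$ and of unit size in the other directions. For each cell let $Y\ge1$ be the least number such that, in that cell,
\[
|\partial_eu-1+\sqrt\delta V|\le Y/\tau^2,\qquad|\nabla_\perp u|\le Y/\tau .
\]
By Lemma \ref{lem-field}(i) the variables $Y$ have uniformly Gaussian tails. They have a finite range of dependence on the lattice of cells. There are at most $C^N$ connected sets of at most $N$ cells that contain the origin. So, with probability at least $1-Ce^{-R/\tau}$, the following holds for every $N\ge R/\tau$: each such set satisfies $\sum Y^2\le CN$.

For a unit vector $\mathbf t$ at an angle $\phi\in[0,\pi]$ to $e$, the identity $n=1-\sqrt\delta V+O(\delta)$ gives
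\[
n-\nabla u\cdot\mathbf t\ge c\phi^2-CY^2/\tau^2 .
\]
We integrate this along a minimizing curve from $0$ to $Re$, whose length is at most $2R$. The curve meets at most $C(R/\tau+\int\phi)$ cells. By minimality, its length inside any cell is $O(\tau)$. Hence
\[
d(0,Re)\ge u(Re)-u(0)+c\int\phi^2-\frac C\tau\Big(\frac R\tau+\int\phi\Big)\ge R-\frac{CR}{\tau^2}-C\tau .\qedhere
\]
\end{proof}

Now let $z=(0,e)$ be the initial state. For $R>0$ let $z'=z'(R)=(Re+y_*,e')$, where $y_*\in e^\perp$ and $e'\in\mathbb S^{d-1}$ are chosen uniformly subject to $|y_*|\le\delta$ and $|e'-e|\le\delta$. The medium seen from $z'$ has the same law as that seen from $z$. We use the scaled coordinates $(s,y)$ of $z$, and the scaled coordinates $(s',y')$ of the time reversal of $z'$. Thus $s$ and $s'$ both increase toward the middle of the segment. Primes will denote objects attached to the reversal of $z'$. We write
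\[
\langle F\rangle=\limsup_{R_1\to\infty}\frac1{R_1}\int_0^{R_1}F(R)\,dR ,
\]
where the limit is taken at fixed $\delta$.

Let $0<\kappa\le1$ and $M,J\ge1$. Let $\mathsf{Reg}$ be the event that
\begin{equation}\label{reg}
d\big((\kappa,y),(\kappa,y')\big)\ge d\big((\kappa,0),(\kappa,0)'\big)-\frac M\tau\,(1+|y|^2+|y'|^2)\qquad\text{for all }|y|,|y'|\le\tau .
\end{equation}
Here the first point of each pair is near $z$, and the second is near $z'$. Let $\mathsf{Dir}$ be the following event. Every minimizing curve that joins the balls of radius $2J\tau$ about $z$ and $z'$ leaves each of these balls in a direction within an angle $1/10$ of the axis, toward the middle, and never returns to it.

\begin{lemma}\label{lem-reg}
We have $\langle\PP(\mathsf{Reg}^c)\rangle\le C/M$, with $C$ independent of $\kappa$. For each fixed $J$, $\langle\PP(\mathsf{Dir}^c)\rangle=o(1)$.
\end{lemma}

\begin{proof}
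For $a\ge2$ let $x_\pm=\pm a\tau e$ and $x_\pm'=(R\mp a\tau)e$, and put
\[
D_a=d(x_+,x_+')+4a\tau-d(x_-,x_-').
\]
Then $\E D_a=\bar d(R-2a\tau)+4a\tau-\bar d(R+2a\tau)$. Averaged over $R$, this tends to $4a\tau(1-\mu)$, which is at most $Ca/\tau$ by Lemma \ref{lem-mu}. Joining $x_-$ to $x_+$ and $x'_-$ to $x'_+$ by segments, and using Lemma \ref{lem-field}(i), we see that the negative part of $D_a$ has mean at most $C_a/\tau$. Therefore
\begin{equation}\label{Da}
\langle\E|D_a|\rangle\le C_a/\tau .
\end{equation}
For any points $x,x'$, the triangle inequality gives
\begin{equation}\label{sandwich}
d(x_-,x_-')-d(x_-,x)-d(x',x_-')\le d(x,x')\le d(x_+,x_+')+d(x,x_+)+d(x',x_+').
\end{equation}

Take $a=2$. We integrate $n$ along the segment from $x_\pm$ to $(\kappa,y)$, and integrate by parts in the term containing $\partial_s\Psi$. For $|y|\le\tau$ this gives
\[
d(x_\pm,(\kappa,y))\le(2\mp\kappa)\tau+\frac C\tau\,(1+\|\Psi\|_{[-2,2]})(1+|y|^2).
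\]
The same holds at the other end, where the offsets $y_*$ and $e'-e$ add only $o(1)(1+|y'|^2)/\tau$. We use the left inequality in \eqref{sandwich} for $(y,y')$ and the right one for $(0,0)$. This proves \eqref{reg} with $M$ replaced by
\[
\tau|D_2|+C(1+\|\Psi\|_{[-2,2]}+\|\Psi'\|_{[-2,2]}).
\]
The first claim follows from \eqref{Da} and Markov's inequality.

Now take $a=10^6J^2$, and use only that $n=1+O(\sqrt\delta)$ along the segments. If $|D_a|\le\tau/10^4$, then \eqref{sandwich} shows that $d(x,x')+\tau s+\tau s'$ is within $\tau/1000$ of a constant, for $x$ and $x'$ in the balls of radius $10J\tau$ about the two ends. A minimizing curve that starts in the ball of radius $2J\tau$ has curvature $O(\sqrt\delta)$, so it is almost straight for a length $7J\tau$. Along this part the remaining distance decreases by $(7J-o(1))\tau$. Hence its direction is within $1/10$ of the axis. After this part the remaining distance is smaller than it is from any point of the ball of radius $2J\tau$, so the curve does not return there. The second claim follows from \eqref{Da}.
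\end{proof}

\subsection{The connecting orbits}

Let $C_1$ be the constant that appears in the proof below; it depends only on $d$. Given $M$, put
\[
M_1=2C_1M+7,\qquad\kappa=\min\Big\{1,\ \frac1{8C_1M},\ \frac{c_0^2}{32M_1}\Big\}.
\]
Choose $g_*\in C_c^\infty(|y|<c_0/2)$ with $0\le g_*\le g_*(0)=M_1$, and define the event
\[
\mathsf{Lens}=\big\{\|\Psi-(s/\kappa)g_*(y)\|_{[0,\kappa]}<1\big\}.
\]
By Lemma \ref{lem-field}, its probability has a limit $p_1>0$. Let $\mathsf{Link}$ be the event that $z$ has a disk, $z'$ is hyperbolic, and $\mathcal D(z)$ meets $W^s(z')$.

\begin{lemma}\label{lem-link}
Suppose that $z$ and the reversal of $z'$ have disks, and that $\mathsf{Lens}$, $\mathsf{Lens}'$, $\mathsf{Reg}$ and $\mathsf{Dir}$ hold. Then $\mathsf{Link}$ holds.
\end{lemma}

\begin{proof}
Let $S$ and $S'$ be the generating functions of the two disks. We minimize
\[
\mathcal A(y,y')=S(y)+S'(y')+\tau\Big[d\big((0,y),(0,y')\big)-d\big((\kappa,0),(\kappa,0)'\big)-2\kappa\tau\Big]
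\]
over $|y|,|y'|\le c_0$. The curve that crosses both slabs along their axes shows that $\mathcal A(0,0)\le-2M_1+6$.

On the event $\mathsf{Dir}$, the minimizing curve for any pair $(y,y')$ crosses the slab $0\le s\le\kappa$ as a graph $y(s)$ with $|\dot y|\le\tau/5$. Let $l$ be the optical length of this part, and put $L=\int_0^\kappa|\dot y|\,ds$. Since $n=1-\tau^{-2}\partial_s\Psi+O(\delta)$,
\[
\tau(l-\kappa\tau)\ge\frac14\int_0^\kappa|\dot y|^2ds-\int_0^\kappa(\partial_s\Psi)(s,y(s))\,ds-o(1).
\]
Write $\Psi=(s/\kappa)g_*+r$, and integrate by parts in the term containing $r$. The last integral is then at most $M_1\xi+C(1+L)^{3/2}$, where $\xi=1$ if the curve meets the support of $g_*$, and $\xi=0$ otherwise. We bound the part of the curve between the two slabs by \eqref{reg}, using $|y(\kappa)|\le1+L$. It follows that $\mathcal A(y,y')$ is at least the sum of two terms, one for each end, of the form
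\[
\frac{L^2}{4\kappa}-C_1M(1+L^2)-M_1\xi\ \ge\ \frac{L^2}{8\kappa}-C_1M-M_1\xi .
\]
Such a term is always at least $-C_1M-M_1$. If $|y|=c_0$, then $\xi=1$ forces $L\ge c_0/2$, and the term is at least $-C_1M$. So on the boundary of the domain,
\[
\mathcal A\ge-M_1-2C_1M>\mathcal A(0,0),
\]
and the minimum is attained at an interior point $(y,y')$.

By the first variation formula, the corresponding minimizing trajectory has $p=\nabla S(y)$ at its starting point. By $\mathsf{Dir}$ it moves toward increasing $s$. Thus it starts in $\mathcal D(z)$. In the same way its reversal starts in the disk of the reversal of $z'$, which means that the trajectory lies in $W^s(z')$.
\end{proof}

\subsection{The Hopf argument}

Fix the medium. For $\varphi\in C_c(\cM)$, let $\varphi^\pm$ be the forward and backward time averages of $\varphi$. By the ergodic theorem for infinite measures, they exist and are equal almost everywhere, and $\varphi^+$ is integrable. The function $\varphi^+$ is constant on weak stable manifolds, and $\varphi^-$ is constant on weak unstable manifolds.

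Choose a sequence $\varphi_i\ge0$ in $C_c(\cM)$ with $\varphi_i=1$ for $|x|\le i$. Let $\cF$ be the invariant set on which $\varphi_i^+>0$ for some $i$. Theorem \ref{thm-deloc} states that $\PP[z\in\cF]\to0$ as $\delta\to0$.

\begin{lemma}\label{lem-hopf}
We have $\langle\PP(\{z\in\cF\}\cap\mathsf{Link})\rangle=0$.
\end{lemma}

\begin{proof}
Let $\mathcal N$ be the invariant null set on which, for some $i$, the two averages $\varphi_i^\pm$ do not exist or are different. Let $z\in\cF\setminus\mathcal N$ have a disk, and choose $i$ with $b:=\varphi_i^-(z)>0$. By (P1), for almost every such $z$ the set $\mathcal D(z)\cap\mathcal N$ has zero $m$-dimensional measure. At all other points of $\mathcal D(z)$ we have $\varphi_i^+=\varphi_i^-=b$.

By (P2), almost every hyperbolic $z'$ whose stable manifold meets $\mathcal D(z)$ therefore satisfies $\varphi_i^+(z')=b$. Since $\varphi_i^+$ is integrable, these $z'$ form a set of finite volume. The volume element of $\cM$ is comparable to $dR\,dy_*\,de'$. Hence the probability of $\mathsf{Link}$, given the medium and $z$, is an integrable function of $R$, and its average over $R$ vanishes. The lemma follows by dominated convergence.
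\end{proof}

\subsection{The proof of Theorem \ref{thm-deloc}}

Fix $\nu>0$. Take $K$ and $c_0$ from Proposition \ref{prop-disk}, and choose $M$ so that $\langle\PP(\mathsf{Reg}^c)\rangle\le\nu$. This determines $\kappa$ and $p_1$. Put $\nu'=\nu p_1^2$, take $J$ and $\cG$ from Proposition \ref{prop-disk}, and let
\[
G=\{(f_{-J},\dots,f_{-1})\in\cG\}\cap\mathsf{Lens}.
\]
By Lemma \ref{lem-maps}, $\PP(G)$ has a limit $p\ge p_1/2$.

By Lemmas \ref{lem-field}(i) and \ref{lem-maps}(ii), after increasing $J$ we can find an event $\tilde G$ with $\PP(G\triangle\tilde G)\le\nu'+o(1)$ that is determined by the restriction of $V$ to
\[
\{-J+1<s<\kappa-2/\tau,\ |y|<J-2\}.
\]
This set is at distance at least two from the complement of $B=\{-J<s<\kappa,\ |y|<J\}$. Define $G'$, $\tilde G'$ and $B'$ in the same way at the other end.

Let $\mathsf{Reg}_0$ be defined by \eqref{reg}, with the infimum in the definition of $d$ taken only over curves that avoid $B\cup B'$. On the event $\mathsf{Dir}$, the minimizing curves in \eqref{reg} do avoid $B\cup B'$. So $\mathsf{Reg}_0$ and $\mathsf{Reg}$ coincide on that event. For large $R$, and given the axis and the offsets, the events $\tilde G$, $\tilde G'$ and $\mathsf{Reg}_0$ are independent. Proposition \ref{prop-disk} and Lemmas \ref{lem-reg} and \ref{lem-link} now give
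\[
\langle\PP(G\cap G'\cap\mathsf{Link}^c)\rangle\le p^2\nu+C\nu'+o(1).
\]
By Lemma \ref{lem-hopf}, the same bound holds for $\langle\PP(G\cap G'\cap\{z\in\cF\})\rangle$.

The events $\tilde G'$ that correspond to distant values of $R$ are independent. So their indicators, averaged over $R$ and the offsets, converge in $L^1$ to $\PP(\tilde G')=p+O(\nu')+o(1)$. We conclude that
\begin{equation}\label{final}
p\,\PP(G\cap\{z\in\cF\})\le p^2\nu+C\nu'+o(1).
\end{equation}

It remains to remove $G$. The set $\cF$ is invariant. By stationarity, the probability in \eqref{final} does not change if the indicator of $G$ is replaced by the average of its time shifts by $K\tau,2K\tau,\dots,kK\tau$. By Lemma \ref{lem-maps}(ii),(iii), the shifted indicators converge in law to a finitely dependent stationary sequence with mean $p$. For a large fixed $k$, their average is therefore within $\nu'+o(1)$ of $p$ in $L^1$. Thus \eqref{final} gives
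\[
\PP[z\in\cF]\le\nu+C\nu'/p^2+o(1)\le C\nu+o(1).
\]
As $\nu$ is arbitrary, the proof is complete. \qed

\appendix
\section{The proof of Lemma \ref{lem-perron}}

Choose orthonormal symplectic coordinates $(\xi,\zeta)$ at each time $k$ so that $E_k=\{\zeta=0\}$. Then
\[
A_k=\begin{pmatrix}a_k&b_k\\0&(a_k^{T})^{-1}\end{pmatrix},\qquad\|b_k\|\le N_k\le e^{\Theta_0+\omega|k|}.
\]
Put $a(j,k)=a_{k-1}\cdots a_j$ for $j\le k\le0$. In this appendix $C$ may depend on $g$ and $\Theta_0$. By \eqref{Theta},
\[
\|a(j,k)^{-1}\|\le Ce^{2\omega|j|-g(k-j)} .
\]
Write $f_k(z)=A_kz+R_k(z)$. Given $\xi_0$, we look for a sequence $z_k=(\xi_k,\zeta_k)$, $k\le0$, with $|z_k|\le re^{-g|k|/2}$, that solves
\begin{align*}
\zeta_k&=\sum_{j<k}\big(a(j+1,k)^T\big)^{-1}R_j^\zeta(z_j),\\
\xi_k&=a(k,0)^{-1}\xi_0-\sum_{j=k}^{-1}a(k,j+1)^{-1}\big(b_j\zeta_j+R_j^\xi(z_j)\big).
\end{align*}
In the second line, $\zeta_j$ stands for the right side of the first. Any solution satisfies $z_{k+1}=f_k(z_k)$.

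For small $r$, the ball $|z|\le re^{-g|j|/2}$ lies in the domain of $f_j$. On this ball $R_j$ vanishes at the origin and has Lipschitz constant at most $Cr^\alpha e^{(\omega-\alpha g/2)|j|}$. Consider two sequences that differ by $D$ in the norm $\sup_ke^{g|k|/2}|z_k|$. The right sides of the first equation then differ by at most
\[
Cr^\alpha D\,e^{(3\omega-(1+\alpha)g/2)|k|}.
\]
Since $(1+\alpha)/2<1$, the sums in the second equation differ by at most
\[
Cr^\alpha D\,e^{(6\omega-(1+\alpha)g/2)|k|}.
\]
As $6\omega<\alpha g/2$, the system defines a contraction with constant $Cr^\alpha$. It maps the ball of radius $r$ into itself if $|\xi_0|\le r/C$. The fixed point is a Lipschitz function of $\xi_0$, and the map $\xi_0\mapsto\zeta_0$ has Lipschitz constant $Cr^\alpha$. It remains to take $r$ small. \qed

\end{document}
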